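\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Fractional Bernoulli problems of higher order]{Regularity and singularities of the free boundary for fractional Bernoulli problems of higher order}
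\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35R35, 35R11, 49Q10, 35S05}
\keywords{Bernoulli problem, higher order fractional Laplacian, Weiss formula, improvement of flatness, singular cones, shape optimization.}

\begin{abstract}
We study minimizers and almost-minimizers of the Bernoulli functional
$$
\int_{\R^n}|(-\Delta)^{s/2}u|^2\,dx+|\{u\neq0\}|,\qquad u\colon\R^n\to\R^m,
$$
for every non-integer $s>1$, a range in which the problem is nonlocal and has no maximum principle.

In every dimension we prove optimal $C^s$ regularity, non-degeneracy and two-sided density estimates. In the plane we find a Weiss type identity valid for all these orders, and we show that the free boundary has locally finite length and is of class $C^{1,\alpha}$ outside a locally finite set. This is sharp: in contrast with the case $s<1$, a singular minimizing cone exists in the plane for every such $s$. The regularity results apply to planar optimal sets for sums of Dirichlet eigenvalues of $(-\Delta)^s$.
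\end{abstract}
\maketitle

\section{Introduction}

Free boundary problems of Bernoulli type describe the competition between an elliptic energy and the measure of the support, and they are the local model for many problems in shape optimization. The basic family of examples is
\begin{equation}\label{J}
J(u)=[u]_s^2+|\{u\neq0\}|,\qquad [u]_s^2=\int_{\R^n}|(-\Delta)^{s/2}u|^2\,dx,\qquad s>0.
\end{equation}
The theory for $s=1$ goes back to Alt and Caffarelli \cite{AC}. Its modern form rests on the monotonicity formula of Weiss \cite{W} and on improvement of flatness \cite{D}; see \cite{MTV} for the application to Dirichlet eigenvalues.

For $s\in(0,1)$ the problem was introduced by Caffarelli, Roquejoffre and Sire \cite{CRS}. Non-negative minimizers are $C^{0,s}$ and their free boundaries are regular outside a set of dimension at most $n-3$, see \cite{DR,DSS,DS,EKPSS}. The same holds for the vectorial problems of \cite{DT,T}. In particular, there are no singular points in the plane. More general kernels are considered in \cite{RW}. The regularity of the free boundary is obtained in this range through comparison principles and Harnack inequalities.

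These tools are lost when $s>1$, and progress is recent. For integer $s$, minimizers are $C^{s-1,\alpha}$ by \cite{F}, and De Philippis, Hirsch and Nahon \cite{DHN} proved optimal $C^{s-1,1}$ regularity and non-degeneracy. For $s=n=2$, Lamboley and Nahon \cite{LN} showed that, near points where the support has density less than one, the free boundary is analytic except at possible corners. They use an epiperimetric inequality and a planar monotonicity formula of Dipierro, Karakhanyan and Valdinoci \cite{DKV}.

This paper deals with the remaining orders, $s\in(1,\infty)\setminus\N$. Here the operator is nonlocal, the maximum principle fails \cite{AJS}, and rearrangement arguments break down \cite{AJ}. Obstacle type problems in the range $1<s<2$ were studied in \cite{DHP,DG}. For \eqref{J} we are not aware of any earlier regularity result, either for the minimizers or for the free boundary.

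\subsection*{Main results and organization of the paper.}
Throughout, $s=k+\theta$ with $k\geq1$ an integer and $\theta\in(0,1)$. We set $L=(-\Delta)^s$, $C^s=C^{k,\theta}$ and $\|u\|_*=\int_{\R^n}|u|(1+|x|)^{-n-2s}dx$.

\begin{defn}
Let $D\subset\R^n$ be open and $\kappa\geq0$. A map $u\colon\R^n\to\R^m$ with $u\in H^s_\loc(D)$ and $\|u\|_*<\infty$ is a \emph{$\kappa$-minimizer} in $D$ if
\begin{equation}\label{min}
2\jp{Lu,\varphi}+[\varphi]_s^2+\int\big(\one_{\{u+\varphi\neq0\}}-\one_{\{u\neq0\}}\big)\,dx\geq-\kappa\|\varphi\|_{L^1}
\end{equation}
for every $\varphi\in H^s(\R^n;\R^m)$ with compact support in $D$. If $\kappa=0$, it is a \emph{minimizer}.
\end{defn}

The left hand side is $J(u+\varphi)-J(u)$ whenever $J(u)$ is finite. The error term is the one used for $s<1$ in \cite{T}, after \cite{MTV}. We write
$$
\Omega(u)=\mathrm{int}(\supp u),\qquad F(u)=\partial(\supp u),\qquad \Theta(u,x)=\lim_{r\to0}\frac{|\Omega(u)\cap B_r(x)|}{|B_r|}.
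$$
Thus nodal sets inside the support do not belong to the free boundary $F(u)$.

\begin{thm}\label{thm1}
Let $u$ be a $\kappa$-minimizer in $D\subset\R^n$. Then $u\in C^s_\loc(D)$, $|F(u)\cap D|=0$, and $u\neq0$ a.e.\ in $\Omega(u)\cap D$. For every $D'\Subset D$ there are $c,r_0>0$ such that, if $x\in F(u)\cap D'$ and $r\leq r_0$, then $B_r(x)$ contains a ball of radius $cr$ where $|u|\geq cr^s$, and a ball of radius $cr$ where $u\equiv0$.
\end{thm}

Our main theorem describes the whole free boundary in the plane.

\begin{thm}\label{thm2}
Let $u$ be a $\kappa$-minimizer in $D\subset\R^2$. Then $F(u)$ has locally finite length in $D$. At every $x\in F(u)\cap D$ the density $\Theta(u,x)$ exists and belongs to $[1/2,1)$, and all blow-up limits are $s$-homogeneous minimizers. Moreover:
\begin{enumerate}
\item[1.] $\mathrm{Reg}(F(u))=\{x\in F(u)\cap D:\Theta(u,x)=1/2\}$ is open in $F(u)$ and is locally the graph of a $C^{1,\alpha}$ function, for every $\alpha\in(0,1)$. At each of its points,
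\begin{equation}\label{expansion}
u(y)=\gamma(x)\big((y-x)\cdot\nu(x)\big)_+^s+O(|y-x|^{s+\alpha}),
\end{equation}
where $\nu$ is the inner unit normal, $\gamma$ is locally $C^{0,\alpha}$, and $|\gamma|=a$ for a constant $a=a(s)>0$.
\item[2.] $\mathrm{Sing}(F(u))=\{x\in F(u)\cap D:\Theta(u,x)>1/2\}$ is locally finite in $D$.
\end{enumerate}
\end{thm}

The singular set cannot be removed from this statement, for any order.

\begin{thm}\label{thm3}
For every non-integer $s>1$ there is an $s$-homogeneous scalar minimizer $u$ in $\R^2$ with $0\in\mathrm{Sing}(F(u))$. Consequently, for every $n\geq2$ there is a minimizer in $\R^n$ whose free boundary is singular along an $(n-2)$-dimensional plane.
\end{thm}

For a bounded measurable set $E$, let $H^s_0(E)$ be the space of functions in $H^s(\R^n)$ that vanish a.e.\ outside $E$. Let $\lambda_i^s(E)$ be the min-max values of $[u]_s^2/\|u\|_{L^2}^2$ on this space.

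\begin{cor}\label{cor.spec}
Let $D\subset\R^2$ be a non-empty bounded open set and $\Lambda>0$. The problem
\begin{equation}\label{shape}
\min\big\{\lambda^s_1(E)+\dots+\lambda^s_m(E)+\Lambda|E| : E\subset D\text{ measurable}\big\}
\end{equation}
has a solution. Every solution coincides a.e.\ with an open set whose boundary in $D$ has locally finite length and is $C^{1,\alpha}$, for all $\alpha<1$, outside a locally finite set. Its first $m$ eigenfunctions belong to $C^s_\loc(D)$.
\end{cor}

\begin{rem}
At a free boundary point $u$ vanishes to the exact order $s$, which is impossible for a smooth function. This rules out points of density one. The same conflict between non-degeneracy and interior regularity gives the upper density estimate for $s<1$ in Tortone \cite[Section 3]{T}. It is absent for integer orders, where density one points do occur.

Two ingredients replace the extension and the maximum principle. The first is an exact identity (Lemma \ref{identity}), which comes from the commutator of $L$ with $|x|^2$ and plays the role of the Weiss formula. The second is that the first variation along holomorphic vector fields has order $2s-2$ rather than $2s$, so that it can be linearized without a Harnack inequality. Both are two-dimensional, and we do not prove regularity of the free boundary for $n\geq3$.
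\end{rem}

Section \ref{s2} contains the first variation formula and the reduction of \eqref{shape} to \eqref{min}. Theorem \ref{thm1} is proved in Section \ref{s3}. The Weiss type formula is derived in Section \ref{s4} and applied to blow-up limits in Section \ref{s5}. Sections \ref{s6} and \ref{s7} complete the proofs of Theorems \ref{thm2} and \ref{thm3}.

\subsection*{Notations.}
We set $(u,v)_\sigma=(2\pi)^{-n}\int|\xi|^{2\sigma}\hat u\cdot\overline{\hat v}\,d\xi$, $[u]_\sigma^2=(u,u)_\sigma$, $\jp{x}=1+|x|$, $\R^2_+=\{x_2>0\}$ and
$$
u_{x,r}(y)=r^{-s}u(x+ry).
$$
A blow-up limit at $x$ is a locally uniform limit of $u_{x,r_j}$ with $r_j\to0$. \emph{Homogeneous} means $s$-homogeneous about the origin, unless otherwise specified. The first vector of the canonical basis of $\R^m$ is $f^1$. Cut-off functions are smooth and take values in $[0,1]$. We use freely the symbolic calculus and the mapping properties of classical pseudodifferential operators \cite[Chapters 7 and 13]{Ta}.

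\section{First variation and almost-minimality}\label{s2}

In this Section we localize the operator and compute the first variation. We then check that the eigenfunctions on optimal sets satisfy \eqref{min}.

The operator $L$ is the convolution with an even distribution, equal to a multiple of $|x|^{-n-2s}$ away from the origin. Cutting this kernel off in a ball, which may be taken as small as needed, we write $L=L_0+L_1$. Here $L_0$ is a symmetric, properly supported pseudodifferential operator, whose symbol differs from $|\xi|^{2s}$ by a function that decays rapidly at infinity with all its derivatives. The operator $L_1$ is symmetric and satisfies
\begin{equation}\label{L1}
|D^iL_1u(x)|\leq C_i\jp{x}^{n+2s}\|u\|_*\qquad\text{for all }i\geq0.
\end{equation}
For an operator $\cD=X\cdot\nabla+\psi$ with real coefficients in $C_c^\infty$, we define
\begin{equation}\label{Q}
Q_\cD(u,v)=\jp{(L_0\cD+\cD^*L_0)u,v}+\int\big(L_1u\cdot\cD v+L_1v\cdot\cD u\big)\,dx,
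\end{equation}
and $Q_\cD(u)=Q_\cD(u,u)$. For smooth $u$ we have $Q_\cD(u)=2\jp{Lu,\cD u}$.

\begin{lem}\label{loc}
Let $B\Subset B'$ be balls and $\|u\|_{\sigma}=\|u\|_{H^\sigma(B')}+\|u\|_*$. Suppose that $\varphi$, the cut-off function $\eta$ and the coefficients of $\cD$ are supported in $B$. If $\|u\|_s,\|v\|_s<\infty$, then
\begin{align}
|\jp{Lu,\varphi}|&\leq C\|u\|_s\|\varphi\|_{H^s},\label{la}\\
\big|[\eta u]_s^2-\jp{Lu,\eta^2u}\big|&\leq C\|u\|_{s-1}^2,\label{lb}\\
|Q_\cD(u,v)|&\leq C\|u\|_s\|v\|_s.\label{lc}
\end{align}
The last constant is bounded linearly by finitely many derivatives of $X$ and $\psi$.
\end{lem}
\begin{proof}
The contributions of $L_1$ are controlled by \eqref{L1}. The operators $L_0$ and $L_0\cD+\cD^*L_0$ have order $2s$, since $\cD+\cD^*$ has order zero. Finally, $\eta L_0\eta-\frac12(\eta^2L_0+L_0\eta^2)=-\frac12[\eta,[\eta,L_0]]$ has order $2s-2$.
\end{proof}

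\begin{lem}\label{firstvar}
Let $u$ be a $\kappa$-minimizer in a ball, and let the coefficients of $\cD=X\cdot\nabla+\psi$ have compact support in that ball. Then
$$
\Big|Q_\cD(u)-\int_{\{u\neq0\}}\dv X\,dx\Big|\leq\kappa\|\cD u\|_{L^1}.
$$
\end{lem}
\begin{proof}
Let $\Phi_t$ be the flow of $X$ and $S_tu=\exp(\int_0^t\psi\circ\Phi_\tau\,d\tau)\,u\circ\Phi_t$, so that $\partial_tS_tu=\cD S_tu$. For $\varphi_t=S_tu-u$ we have
$$
2\jp{Lu,\varphi_t}+[\varphi_t]_s^2=\int_0^tQ_\cD(S_\tau u)\,d\tau.
$$
This follows by differentiation when $u$ is smooth, and in general by density and Lemma \ref{loc}. As $S_t$ is strongly continuous on $H^s$, the right hand side is $tQ_\cD(u)+o(t)$. The measure term in \eqref{min} is $-t\int_{\{u\neq0\}}\dv X+o(t)$. Since $u\in H^1_\loc$, we also have $\|\varphi_t\|_{L^1}=|t|\|\cD u\|_{L^1}+o(t)$. We conclude by letting $t\to0^\pm$.
\end{proof}

\begin{rem}\label{scaling}
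If $u$ is a $\kappa$-minimizer in $D$, then $u_{x,r}$ is a $\kappa r^s$-minimizer in $(D-x)/r$. If a cut-off function $\chi$ equals one near the closure of $D'\Subset D$, then $|L(u-\chi u)|\leq C\|u\|_*$ in $D'$. Hence $\chi u$ is a $(\kappa+C\|u\|_*)$-minimizer in $D'$.
\end{rem}

The orthogonality constraint for eigenfunctions is removed as in \cite{MTV,T}.

\begin{prop}\label{spec}
Let $n=2$. Problem \eqref{shape} has a solution. If $E$ is a solution and $V$ is the vector of its first $m$ orthonormal eigenfunctions, then $E=\{V\neq0\}$ a.e., and $V/\sqrt\Lambda$ is a $\kappa$-minimizer in every sufficiently small ball $B\subset D$, for some $\kappa$.
\end{prop}
\begin{proof}
By Ky Fan's principle, \eqref{shape} is equivalent to minimizing $J_\Lambda(V)=[V]_s^2+\Lambda|\{V\neq0\}|$ among $V\in H^s_0(D;\R^m)$ with $\int V\otimes V=I$. A minimum exists by Rellich's theorem and Fatou's lemma, and optimality of $E$ forces $E=\{V\neq0\}$ a.e.

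Let $\varphi$ be supported in $B$. We may assume $J_\Lambda(V+\varphi)\leq J_\Lambda(V)$. Then $\varphi$ is bounded in $H^s(\R^2)\subset L^\infty$, so the Gram matrix $G$ of $V+\varphi$ satisfies $|G-I|\leq C\|\varphi\|_{L^1}\leq1/2$ if $B$ is small. The vector $G^{-1/2}(V+\varphi)$ is admissible and has the same zero set as $V+\varphi$. Therefore $J_\Lambda(V)\leq(1+C\|\varphi\|_{L^1})J_\Lambda(V+\varphi)\leq J_\Lambda(V+\varphi)+C'\|\varphi\|_{L^1}$.
\end{proof}

\section{$C^s$-regularity, non-degeneracy and density estimates}\label{s3}

In this Section the dimension is arbitrary. We prove Theorem \ref{thm1}, together with the compactness result used in the rest of the paper.

\subsection{Optimal regularity}
Let $\eta\in C_c^\infty(B_2)$ equal one on $B_{3/2}$. The Schauder estimate for the elliptic operator $L_0$ and \eqref{L1} give, since $B^s_{\infty,\infty}=C^s$ for $s\notin\N$,
\begin{equation}\label{schauder}
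\|u\|_{C^s(B_1)}\leq C\big(\|\eta Lu\|_{B^{-s}_{\infty,\infty}}+\|u\|_*\big).
\end{equation}
This applies in particular when $Lu$ is bounded in $B_2$. Likewise, $u$ is smooth in any open set where $Lu=0$.

\begin{prop}\label{optimal}
If $u$ is a $\kappa$-minimizer in $B_2$, then $\|u\|_{C^s(B_1)}\leq C(1+\kappa+\|u\|_*)$.
\end{prop}
\begin{proof}
Using $t\varphi$ in \eqref{min} and optimizing in $t\in\R$, we find
\begin{equation}\label{dual}
|\jp{Lu,\varphi}|\leq|\{u=0\}\cap\supp\varphi|^{1/2}[\varphi]_s+\tfrac\kappa2\|\varphi\|_{L^1}.
\end{equation}
Let $\phi\in C_c^\infty(B_1)$ with $\|\phi\|_{C^{k+1}}\leq1$, let $x\in\R^n$, $r\leq1$, and $\varphi=\eta\,r^{-n}\phi((\cdot-x)/r)$. Then $[\varphi]_s\leq Cr^{-n/2-s}$, so $|\jp{Lu,\varphi}|\leq C(1+\kappa)r^{-s}$. By the characterization of Besov spaces through local means \cite{Tr}, this gives $\|\eta Lu\|_{B^{-s}_{\infty,\infty}}\leq C(1+\kappa)$. Now apply \eqref{schauder}.
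\end{proof}

\subsection{Non-degeneracy}
Set $\cN(u)=\|u\|_{H^k(B_1)}+\|u\|_*$. The next Lemma uses only competitors that decrease $|u|$, which will matter in Section \ref{s7}.

\begin{lem}\label{nondeg}
Let $u\in H^s(B_1)$ with $\|u\|_*<\infty$ satisfy \eqref{min} for $\varphi=-\eta u$, for all cut-off functions $\eta\in C_c^\infty(B_1)$. Then
\begin{equation}\label{cacc}
\|u\|_{H^s(B_{7/8})}\leq C(\cN(u)+\kappa).
\end{equation}
There is $\eps_0=\eps_0(n,m,s)>0$ such that $u=0$ a.e.\ in $B_{1/2}$ if $\cN(u)+\kappa\leq\eps_0$.
\end{lem}
\begin{proof}
Put $\tau=\cN(u)+\kappa$. Taking $\varphi=-t\eta^2u$ with $t\to0^+$ gives $\jp{Lu,\eta^2u}\leq\frac\kappa2\|\eta^2u\|_{L^1}$. Since $s-1<k$, \eqref{cacc} follows from \eqref{lb}. Next take $\varphi=-\eta u$, with $\eta\in C_c^\infty(B_{3/4})$ equal to one on $B_{1/2}$. By \eqref{la} and \eqref{cacc},
\begin{equation}\label{meas}
|\{u\neq0\}\cap B_{1/2}|\leq C\tau^2.
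\end{equation}
We have $H^s\subset W^{k,p}$ for some $p>2$, and $D^iu=0$ a.e.\ on $\{u=0\}$ for $i\leq k$. H\"older's inequality gives $\|u\|_{H^k(B_{1/2})}\leq C\tau^{2-2/p}$. Hence, for $r\leq1/2$,
$$
\cN(u_{0,r})+\kappa r^s\leq C_r\|u\|_{H^k(B_{1/2})}+Cr^s\|u\|_*+\kappa r^s\leq C_r\tau^{2-2/p}+Cr^s\tau.
$$
This is at most $\tau/2$ if we fix $r$ small and then take $\tau$ small. By iteration and \eqref{meas}, the set $\{u\neq0\}$ has density zero at the origin. After decreasing $\eps_0$, the same applies to $u_{x,1/2}$ for every $x\in B_{1/2}$, and Lebesgue's density theorem concludes the proof.
\end{proof}

For a $\kappa$-minimizer in $D$ we thus have
\begin{equation}\label{ND}
\cN(u_{x,r})+\kappa r^s\geq\eps_0\qquad\text{if }x\in\supp u\text{ and }B_r(x)\Subset D.
\end{equation}

\begin{lem}\label{degenerate}
Let $u\in C^k(\R^n)$ with $[D^ku]_{C^{0,\theta}(\R^n)}<\infty$. Then $\cN(u_{x,r})\to0$ as $r\to0$ in each of the following cases:
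\begin{enumerate}
\item[(i)] $x$ is a density point of $\{u=0\}$;
\item[(ii)] $u$ is smooth near $x$ and $D^iu(x)=0$ for $i\leq k$.
\end{enumerate}
\end{lem}
\begin{proof}
In case (i) we also have $D^iu(x)=0$ for $i\leq k$, since these derivatives are continuous and vanish a.e.\ on $\{u=0\}$. So the functions $u_{x,r}$ are bounded by $C|y|^s$ and precompact in $C^k_\loc$. They tend to zero locally in measure: by assumption in case (i), and because $k+1>s$ in case (ii).
\end{proof}

Let $u$ be a $\kappa$-minimizer in $D$. After a cut-off, \eqref{ND} and case (i) show that $u\neq0$ a.e.\ in $\supp u\cap D$. In particular $|F(u)\cap D|=0$ and, by \eqref{dual},
\begin{equation}\label{eq}
|Lu|\leq\kappa/2\qquad\text{in }\Omega(u)\cap D.
\end{equation}

\subsection{Compactness and density estimates}
Fix $M>0$. From now on, constants may depend on $M$. For $R\in(0,\infty]$, let $\cM_R$ be the class of all $u\in C^k(\R^n;\R^m)$ such that
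$$
[D^ku]_{C^{0,\theta}(\R^n)}\leq M,\qquad u\text{ is an $R^{-s}$-minimizer in }B_R,\qquad 0\in F(u).
$$
These classes decrease as $R$ increases. If $u\in\cM_R$ and $x\in F(u)\cap B_{R/2}$, then $u_{x,r}\in\cM_{R/(2r)}$. Since $\R^n\setminus\Omega(u)$ is the closure of $\R^n\setminus\supp u$, every $u\in\cM_R$ satisfies
\begin{equation}\label{growth}
|D^iu(y)|\leq C\dist(y,\R^n\setminus\Omega(u))^{s-i}\leq C|y|^{s-i},\qquad i\leq k.
\end{equation}

Let now $u$ be any $\kappa$-minimizer in $D$ and $D'\Subset D$. By Remark \ref{scaling} and Proposition \ref{optimal}, after multiplying $u$ by a cut-off function we have $u_{x,r}\in\cM_{c/r}$ for all $x\in F(u)\cap D'$, with suitable $M$ and $c>0$. The cut-off does not affect local statements or blow-up limits, and we leave it implicit.

We write $u_j\to u$ if $u_j\in\cM_{R_j}$, $R_j\to\infty$, and $u_j$ converges to $u$ locally uniformly. By \eqref{growth}, every sequence $u_j\in\cM_{R_j}$ with $R_j\to\infty$ has a convergent subsequence.

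\begin{prop}\label{compact}
Let $u_j\to u$. Then $u\in\cM_\infty$, and:
\begin{enumerate}
\item[(i)] $u_j$ converges to $u$ in $C^k_\loc$, in $H^s_\loc$ and in the norm $\|\cdot\|_*$;
\item[(ii)] every compact set disjoint from $\supp u$ is disjoint from $\supp u_j$ for large $j$, and $\one_{\Omega(u_j)}\to\one_{\Omega(u)}$ a.e.;
\item[(iii)] $\dist(x,F(u_j))\to0$ for every $x\in F(u)$.
\end{enumerate}
\end{prop}
\begin{proof}
Convergence in $C^k_\loc$ and in $\|\cdot\|_*$ follows from \eqref{growth}, and weak convergence in $H^s_\loc$ from \eqref{cacc}. Suppose that $x$ is a subsequential limit of points of $\supp u_j$. By \eqref{ND},
\begin{equation}\label{NDlim}
\cN(u_{x,r})\geq\eps_0\qquad\text{for all }r>0.
\end{equation}
By Lemma \ref{degenerate}, $x$ is not a density point of $\{u=0\}$, and in particular $x\in\supp u$. This proves the first part of (ii), and shows that $\one_{\{u_j\neq0\}}\to\one_{\{u\neq0\}}$ a.e.

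Let $\varphi\in H^s$ have compact support, and denote by $I(\varphi)$ the left hand side of \eqref{min} for $u$. Take a cut-off function $\eta\in C_c^\infty$ equal to one on $\supp\varphi$. Set $d_j=u_j-u$, $\varphi_j=\varphi-\eta^2d_j$ and $\zeta=\eta\sqrt{2-\eta^2}$. By weak convergence and \eqref{lb},
\begin{align*}
2\jp{Lu_j,\varphi_j}+[\varphi_j]_s^2&=2\jp{Lu,\varphi}+[\varphi]_s^2-\jp{Ld_j,(2\eta^2-\eta^4)d_j}+o(1)\\
&=2\jp{Lu,\varphi}+[\varphi]_s^2-[\zeta d_j]_s^2+o(1).
\end{align*}
The function $u_j+\varphi_j$ equals $u+\varphi$ on $\{\eta=1\}$. Elsewhere it vanishes wherever both $u$ and $u_j$ do. Thus \eqref{min} for $u_j$ gives $\limsup_j[\zeta d_j]_s^2\leq I(\varphi)$. Hence $u$ is a minimizer, and the choice $\varphi=0$ gives strong convergence. This completes (i) and (ii).

By \eqref{NDlim} at $x=0$, we have $0\in\supp u$. If $0\in\Omega(u)$, then $u$ is smooth near the origin by \eqref{eq}, and \eqref{growth} and Lemma \ref{degenerate}(ii) contradict \eqref{NDlim}. So $0\in F(u)$ and $u\in\cM_\infty$.

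Finally, a ball centered on $F(u)$ meets both $\{u\neq0\}$ and the complement of $\supp u$. By (i) and (ii) the same holds for $u_j$ when $j$ is large, which gives (iii).
\end{proof}

\begin{cor}\label{clean}
There are $R_0,c>0$ such that, for all $u\in\cM_{R_0}$, the ball $B_1$ contains a ball of radius $c$ where $|u|\geq c$ and a ball of radius $c$ where $u\equiv0$.
\end{cor}
\begin{proof}
Otherwise take $u_j\in\cM_j$ violating the claim with $c=1/j$, and a subsequence $u_j\to u$. Since $0\in F(u)$, there is a closed ball in $B_1$ on which $u\neq0$, and another one disjoint from $\supp u$. This contradicts Proposition \ref{compact}.
\end{proof}

Theorem \ref{thm1} follows from Proposition \ref{optimal}, the discussion before \eqref{eq}, and Corollary \ref{clean}.

\section{A Weiss type formula}\label{s4}

From now on $n=2$. In this Section we relate the density of $\Omega(u)$ at the origin to the $H^{s-1}$ seminorm of $(x\cdot\nabla u-su)/|x|^2$. For $s=1$, the square of this seminorm is the integral of the derivative of the Weiss energy \cite{W}, up to a factor.

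Given a function $g$ and $r>0$, we set
$$
\rho=|x|^2+r^2,\qquad w=\frac{x\cdot\nabla g-sg}{|x|^2},\qquad w_r=\frac{x\cdot\nabla g-sg}{\rho},\qquad z_r=\frac{r^2g}{\rho^2},\qquad \cD_rg=w_r+z_r.
$$

\begin{lem}\label{identity}
For every $g\in C_c^\infty(\R^2;\R^m)$,
$$
(g,\cD_rg)_s=-2s\big([w_r+z_r]_{s-1}^2-[z_r]_{s-1}^2\big).
$$
\end{lem}
\begin{proof}
Let $A=x\cdot\nabla+2-s$. By the scaling of the seminorms, for $f,h\in C_c^\infty$,
\begin{equation}\label{skew}
(Af,h)_{s-1}=-(f,Ah)_{s-1},\qquad (Af,h)_s+(f,Ah)_s=2(f,h)_s.
\end{equation}
Moreover $\widehat{Af}=-(\xi\cdot\nabla+s)\hat f$ and $\Delta(|\xi|^{2s}\hat f)-|\xi|^{2s}\Delta\hat f=4s|\xi|^{2s-2}(\xi\cdot\nabla+s)\hat f$. Hence
\begin{equation}\label{comm}
(\rho f,h)_s=(f,\rho h)_s-4s(Af,h)_{s-1}.
\end{equation}
Put $v=g/\rho$, so that $Ag=\rho Av+2g-2r^2v$ and $Av=w_r+2z_r$. From \eqref{skew} and \eqref{comm} we get, respectively,
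$$
(g,Av)_s=2r^2[v]_s^2-(\rho Av,v)_s,\qquad (g,Av)_s=(v,\rho Av)_s-4s[Av]_{s-1}^2.
$$
Thus $(g,Av)_s=r^2[v]_s^2-2s[Av]^2_{s-1}$. Since $r^2v=\rho z_r$, the same two formulas give $r^2[v]_s^2=(z_r,g)_s+4s(z_r,Av)_{s-1}$. Therefore
$$
(g,Av-z_r)_s=-2s\big([Av]_{s-1}^2-2(z_r,Av)_{s-1}\big),
$$
which is the claim.
\end{proof}

The rescaling $f^{[r]}(x)=r^{2-s}f(rx)$ preserves $[f]_{s-1}$. The next Lemma uses again that $s$ is not an integer.

\begin{lem}\label{vanish}
Let $f_j$ converge strongly in $H^{s-1}(\R^2)$, with $|f_j|\leq C|x|^{s-2}$, and let $T>0$. Then $\|f_j^{[r]}\|_{H^{s-1}(B_T)}$ is bounded uniformly in $j$ and $r>0$, and it tends to zero if $r=r_j\to0$.
\end{lem}
\begin{proof}
The functions $f_j^{[r]}$ are bounded by $C|x|^{s-2}\in L^2_\loc$. The Gagliardo seminorm of order $\theta$ of $D^{k-1}f_j^{[r]}$ on $B_T$ equals that of $D^{k-1}f_j$ on $B_{Tr}$. This gives the uniform bound. If $r_j\to0$, these seminorms tend to zero by equi-integrability. By Rellich's theorem, every subsequence of $f_j^{[r_j]}$ has a further subsequence converging in $H^{s-1}_\loc$ to a polynomial $P$ with $|P|\leq C|x|^{s-2}$ on $\R^2$. As $s-2$ is not an integer, $P=0$.
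\end{proof}

Fix cut-off functions $\zeta\in C_c^\infty(B_2)$, $\chi\in C_c^\infty(B_4)$ and $\tilde\chi\in C_c^\infty(B_5)$, equal to one on $B_1$, $B_3$ and $B_4$ respectively. For $u\in\cM_8$ we use the notation above with $g=\chi u$.

\begin{thm}\label{weiss}
Let $u\in\cM_8$. Then $w\in H^{s-1}(\R^2)$ and $\Theta(u,0)$ exists. Every blow-up limit $u_0$ at the origin is homogeneous, with $\Theta(u_0,0)=\Theta(u,0)$. Moreover, the quantity
$$
W(u)=\pi\,\Theta(u,0)+2s\,[w]_{s-1}^2
$$
satisfies $W(u_j)\to W(u)$ whenever $u_j\to u$.
\end{thm}
\begin{proof}
By \eqref{cacc} we have $\|g\|_{H^s}\leq C$, and $g$ is a $C$-minimizer in $B_2$. By \eqref{growth},
\begin{equation}\label{pointwise}
|w|\leq C|x|^{s-2},\qquad |w_r-w|+|z_r|\leq C|x|^{s-2}\frac{r^2}{\rho}\leq Cr|x|^{s-3}.
\end{equation}
In particular $w_r\to w$ and $z_r\to0$ in $L^2$ as $r\to0$.

\smallskip
\emph{Step 1 -- An almost constant quantity.} Define
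$$
W_r(u)=\int_{\Omega(u)}\zeta\,\frac{r^2}{\rho^2}\,dx+2s\big([w_r+z_r]_{s-1}^2-[z_r]_{s-1}^2\big).
$$
By density, Lemma \ref{identity} says that the last term is $-\frac12Q_{\tilde\chi\cD_r}(g)$. The vector field of $\cD_r$ is $x/\rho$, and $\dv(x/\rho)=2r^2/\rho^2$. Hence
$$
2W_r(u)=\Big(\int_{\Omega(u)}\dv\frac{\zeta x}{\rho}\,dx-Q_{\zeta\cD_r}(g)\Big)-\int_{\Omega(u)}\frac{x\cdot\nabla\zeta}{\rho}\,dx-Q_{(\tilde\chi-\zeta)\cD_r}(g).
$$
Let $0<r'<r\leq1$. We apply Lemma \ref{firstvar} to $\zeta(\cD_r-\cD_{r'})$ and use \eqref{pointwise}, noting that $|x|^{s-3}\in L^1_\loc$. This shows that the term in parentheses changes by at most $Cr$ between $r$ and $r'$. The coefficients in the other two terms vanish in $B_1$, so these terms change by at most $Cr^2$, by \eqref{lc}. Thus $W_0(u)=\lim_{r\to0}W_r(u)$ exists and $|W_r-W_0|\leq Cr$ uniformly on $\cM_8$. Each $W_r$ is continuous along $u_j\to u$ by Proposition \ref{compact}, and so is $W_0$.

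\smallskip
\emph{Step 2 -- Convergence of $w_r$.} Let $\mathcal A_0=B_2$, and $\mathcal A_l=B_2\setminus\overline{B_{1/4}}$ for $l\geq1$. A dyadic partition of unity and scaling give
\begin{equation}\label{dyadic}
\Big[\frac{r^2}{\rho}f\Big]_{s-1}\leq C\sum_{l\geq0}4^{-l}\big\|f^{[2^lr]}\big\|_{H^{s-1}(\mathcal A_l)}.
\end{equation}
For $f=g/\rho$ we have $f^{[2^lr]}=g_{0,2^lr}/(|x|^2+4^{-l})$, which is bounded in $C^k(\mathcal A_l)$ by \eqref{growth}. Hence $[z_r]_{s-1}\leq C$. By Step 1 also $[w_r]_{s-1}\leq C$, and therefore $w\in H^{s-1}$.

Now $w-w_r=r^2w/\rho$. By \eqref{dyadic} with $f=w$, Lemma \ref{vanish} and dominated convergence, $w_r\to w$ strongly in $H^{s-1}$. Since $z_r\rightharpoonup0$ weakly in $H^{s-1}$, we get $[w_r+z_r]_{s-1}^2-[z_r]^2_{s-1}\to[w]_{s-1}^2$.

\smallskip
\emph{Step 3 -- Blow-up limits.} Let $u_{0,r_j}\to u_0$ with $r_j\to0$. In $B_{3/r}$ we have $w^{[r]}=(x\cdot\nabla u_{0,r}-su_{0,r})/|x|^2$. So Lemma \ref{vanish} gives $x\cdot\nabla u_0=su_0$. As $\Omega(u_0)$ is a cone,
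$$
W_0(u)-2s[w]_{s-1}^2=\int_{\Omega(u_0)}\frac{dx}{(1+|x|^2)^2}=|\Omega(u_0)\cap B_1|=\lim_{j\to\infty}\frac{|\Omega(u)\cap B_{r_j}|}{r_j^2}.
$$
The left hand side does not depend on the sequence. Hence the density exists and $W=W_0$.
\end{proof}

\begin{cor}\label{usc}
If $u_j\to u$, then $\limsup_j\Theta(u_j,0)\leq\Theta(u,0)$. If in addition $\Theta(u_j,0)\to\Theta(u,0)$, then every limit of $(u_j)_{0,r_j}$ with $r_j\to0$ is homogeneous.
\end{cor}
\begin{proof}
Let $w^j$ be the function $w$ associated with $u_j$. By Theorem \ref{weiss} it is bounded in $H^{s-1}$, and by \eqref{pointwise} it converges to $w$ in $L^2$. The first claim follows from weak lower semicontinuity and $W(u_j)\to W(u)$. If the densities converge, then $[w^j]_{s-1}\to[w]_{s-1}$. So $w^j\to w$ strongly, and Lemma \ref{vanish} applies.
\end{proof}

\section{Analysis of the blow-up limits}\label{s5}

In this Section we show that $1/2$ is the lowest possible density. We deduce that, near a point with this density, the solution is flat at all small scales. A \emph{half-plane solution} is a minimizer in $\R^2$ of the form $\gamma\,(x\cdot\nu)_+^s$, with $\gamma\in\R^m\setminus\{0\}$ and $|\nu|=1$.

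\begin{prop}\label{cones}
Let $u\in\cM_\infty$ be homogeneous. Then $F(u)\neq\{0\}$, and every blow-up limit at a point of $F(u)\setminus\{0\}$ is a half-plane solution. Moreover $1/2\leq\Theta(u,0)<1$. If $\Theta(u,0)=1/2$, or if $u$ is also homogeneous about a second point, then $u$ is a half-plane solution. All half-plane solutions have the same amplitude $|\gamma|=a$, which depends only on $s$.
\end{prop}
\begin{proof}
Since $0\in F(u)$, the closed cone $\supp u$ has non-empty interior and non-empty complement. Hence $\Theta(u,0)<1$, and $F(u)$ meets the unit circle.

A homogeneous element of $\cM_\infty$ that is invariant in one direction has the form $\gamma(x\cdot\nu)_+^s+\gamma'(x\cdot\nu)_-^s$. Exactly one of $\gamma,\gamma'$ is non-zero, because the origin is a free boundary point. So it is a half-plane solution. This applies to $u$ if it is homogeneous about a point $y\neq0$, since then $y\cdot\nabla u=0$. It also applies to the blow-up limits at $y\in F(u)\setminus\{0\}$, by Theorem \ref{weiss} and the identity $(y+rx)\cdot\nabla u_{y,r}=sr\,u_{y,r}$.

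For such $y$ we have $\Theta(u,ty)=1/2$ for all $t>0$, and $u_{ty,1}\to u$ as $t\to0$. Corollary \ref{usc} gives $\Theta(u,0)\geq1/2$. In case of equality it also gives that $(u_{ty,1})_{0,t}=u_{y,1}$ is homogeneous, so $u$ is a half-plane solution.

Finally, choose $\cD=X\cdot\nabla$ with $\int_{\R^2_+}\dv X=1$. For a half-plane solution with $\nu=e_2$, Lemma \ref{firstvar} reads $|\gamma|^2Q_\cD((x_2)_+^s)=1$. This determines $|\gamma|$.
\end{proof}

By Theorem \ref{weiss}, it follows that $1/2\leq\Theta(u,x)<1$ for every $\kappa$-minimizer in $D$ and every $x\in F(u)\cap D$. For $u\in\cM_R$, $x\in F(u)$ and $r>0$, we define
$$
\beta_u(x,r)=\min\big\{\|u_{x,r}-\gamma\,(y\cdot\nu)_+^s\|_{L^\infty(B_1)}:\gamma\in\R^m,\ |\nu|=1\big\}.
$$
The length of $\gamma$ is left free in this definition. By \eqref{growth}, $\beta_u\leq C_0$ for a constant $C_0$.

\begin{prop}\label{flat}
Let $u_j\to u$ with $\Theta(u,0)=1/2$. If $x_j\in F(u_j)$, $x_j\to0$ and $r_j\to0$, then $\beta_{u_j}(x_j,r_j)\to0$.
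\end{prop}
\begin{proof}
Let $v\in\cM_\infty$ be a subsequential limit of $(u_j)_{x_j,r_j}$, and let $y\in F(v)$. By Proposition \ref{compact}(iii), there are $y_j\in F(u_j)$ with $(y_j-x_j)/r_j\to y$. Then $(u_j)_{y_j,1}\to u$ and $\Theta(u_j,y_j)\geq1/2$. By Corollary \ref{usc} these densities converge to $1/2$, and $v(y+\cdot)=\lim_j(u_j)_{y_j,r_j}$ is homogeneous. Thus $v$ is homogeneous about each point of $F(v)$. By Proposition \ref{cones}, it is a half-plane solution.
\end{proof}

\section{Regularity of $\mathrm{Reg}(F(u))$}\label{s6}

In this Section we turn the flatness of Proposition \ref{flat} into a power decay, and we prove Theorem \ref{thm2}. We argue by compactness and linearization, as in \cite{D,DR}. Compactness comes here from assuming flatness at all points and scales at once, in the spirit of Simon's proof of the Schauder estimates \cite{S}. We fix $\alpha\in(0,1)$.

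\subsection{The linearized problem}
Let $\mathcal S_0$ be the set of functions $\psi$ on $\R$ with $\hat\psi\in C_c^\infty(\R\setminus\{0\})$. We denote by $\psi\,*$ the convolution in the variable $x_1$, and by $|D_1|$ the Fourier multiplier $|\xi_1|$. We use the classical Wiener--Hopf factorization (see \cite{G})
$$
L=\Lambda_-^s\Lambda_+^s,\qquad \Lambda_\pm=|D_1|\pm\partial_2.
$$
All the powers $\Lambda_\pm^\sigma$ act on tempered distributions whose spectrum in $\xi_1$ is a compact subset of $\R\setminus\{0\}$. By the Paley--Wiener theorem, they preserve the property of being supported in $\{\pm x_2\geq0\}$.

For $\mu,\sigma>0$, the Fourier transform of $t_+^{\sigma-1}e^{-\mu t}$ is $\Gamma(\sigma)(\mu+i\xi_2)^{-\sigma}$. Take $\sigma=s$ or $\sigma=s+1$, and multiply by $(\mu^2+\xi_2^2)^s$. The result is holomorphic in $\{\im\xi_2>0\}$, except for a simple pole at $i\mu$ in the second case. With $z=x_1+ix_2$, we obtain
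\begin{equation}\label{explicit}
L\big((x_2)_+^{s-1}e^{i\mu z}\big)=0,\qquad L\big((x_2)_+^{s}e^{i\mu z}\big)=\Gamma(s+1)(2\mu)^se^{i\mu z}\qquad\text{in }\R^2_+.
\end{equation}
Letting $\mu\to0$ gives $L(x_2)_+^s=0$ in $\R^2_+$. Differentiating along rotations, we also get $L(x_1(x_2)_+^{s-1})=0$ there.

\begin{lem}\label{linear}
Let $q\in C(\overline{\R^2_+})$ with $|q|\leq C\jp{x}^{1+\alpha}$, and suppose that $v=(x_2)_+^{s-1}q$ solves $Lv=0$ in $\R^2_+$. Then:
\begin{enumerate}
\item[(i)] $\psi*q(\cdot,x_2)=e^{-x_2|D_1|}(\psi*q(\cdot,0))$ for every $\psi\in\mathcal S_0$;
\item[(ii)] if $q(x_1,0)=\lambda x_1$, then $q=\lambda x_1+\lambda'x_2$ for some constant $\lambda'$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The distribution $\Lambda_+^s(\psi*v)=\Lambda_-^{-s}(\psi*Lv)$ is supported in both closed half-planes, hence on $\{x_2=0\}$. So it is a finite sum $\sum_{l\geq0}\Lambda_+^l(g_l\otimes\delta_0)$, where each $g_l$ has its spectrum in $\supp\hat\psi$. Therefore
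$$
\psi*v=\sum_{l\geq0}\frac{x_2^{s-1-l}}{\Gamma(s-l)}\,e^{-x_2|D_1|}g_l\qquad\text{in }\R^2_+.
$$
None of the factors $1/\Gamma(s-l)$ vanishes. Letting $x_2\to0$, we find $g_l=0$ for $l\geq1$, starting from the largest index, and then $g_0=\Gamma(s)\,\psi*q(\cdot,0)$.

(ii) We first consider a solution $f$ with the same growth as $v$, vanishing for $x_2\leq0$ and depending only on $t=x_2$. Let $E_\pm^\sigma=t_\pm^{\sigma-1}/\Gamma(\sigma)$, continued analytically in $\sigma$. The one-dimensional convolutions $E_+^{-s}*f$ and $E_-^s*Lf$ are tempered, and supported in $[0,\infty)$ and $(-\infty,0]$ respectively. Their Fourier transforms agree away from the origin, so they differ by a polynomial. Thus $E_+^{-s}*f$ is the sum of a polynomial restricted to $(0,\infty)$ and a distribution supported at $0$. Convolving with $E_+^s$, we see that on $(0,\infty)$ the function $f$ is a finite combination of the powers $t^{s+l}$, $l\in\mathbb Z$.

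Subtracting $\lambda x_1(x_2)_+^{s-1}$, we may assume $\lambda=0$. By (i), the spectrum of $q(\cdot,x_2)$ is contained in $\{0\}$. The growth bound then gives $v=v_0(x_2)+x_1v_1(x_2)$. Both $v_0$ and $v_1$ are $o(t^{s-1})$ at $0$. At infinity, $v_0=O(t^{s+\alpha})$ and $v_1=O(t^{s-1+\alpha})$, as one sees by taking $x_1=0$ and $x_1=t$. Since $v_1=v(\cdot+e_1)-v$ is a solution, it must vanish. Then $v_0$ is a solution, hence a multiple of $t_+^s$.
\end{proof}

\subsection{The improvement of flatness lemma}
We need an elementary fact. Let $P=\gamma(y\cdot\nu)_+^s$ and $P'=\gamma'(y\cdot\nu'-h)_+^s$, with $|\nu|=|\nu'|=1$ and $c\leq|\gamma|\leq C$. If $\|P-P'\|_{L^\infty(B_1)}$ is small, then
\begin{equation}\label{param}
|\gamma-\gamma'|+|\nu-\nu'|+|h|\leq C\|P-P'\|_{L^\infty(B_1)}.
\end{equation}
Indeed, on $B_{1/4}(\nu/2)$ the functions $|P|^{1/s}$ and $|P'|^{1/s}$ are affine and bounded away from zero, and it suffices to compare their coefficients.

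\begin{lem}\label{improve}
There is $\eps_1\in(0,1)$ with the following property. If $0<\eps\leq\eps_1$, $u\in\cM_{1/\eps}$ and
\begin{equation}\label{hyp}
\beta_u(x,r)\leq\eps\,(1+|x|+r)^\alpha\qquad\text{for all }x\in F(u),\ r>0,
\end{equation}
then $\beta_u(0,1)\leq\eps/2$.
\end{lem}
\begin{proof}
Suppose that the claim fails for a sequence $u_j$ with $\eps_j\to0$. We often drop the index $j$, and we pass to subsequences without mention. Let $(\gamma_{x,r},\nu_{x,r})$ attain $\beta_u(x,r)$. After orthogonal changes of variables in $\R^2$ and $\R^m$, we have $\gamma_{0,1}=a_jf^1$ with $a_j\geq0$, and $\nu_{0,1}=e_2$. Set
$$
U_j=a_jf^1(x_2)_+^s,\qquad v_j=\frac{u_j-U_j}{\eps_j},\qquad \ell_j=\eps_j^{-1/4}.
$$
Below, $p$ denotes exponents that depend only on $s$.

\smallskip
\emph{Step 1 -- Compactness.} Comparing the best approximations in the balls $B_{2^l}$, $l\geq0$, we get from \eqref{hyp}
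\begin{equation}\label{crude}
|u-U|\leq C\eps\jp{y}^{s+\alpha}\qquad\text{in }\R^2.
\end{equation}
Let $1\leq T\leq100\ell$ and $\delta=\eps T^{1+\alpha}$, so that $\delta\to0$ uniformly. Let $x\in F(u)\cap B_{2T}$. By Corollary \ref{clean} and \eqref{hyp}, $c\leq|\gamma_{x,r}|\leq C$ for $r\leq4T$. In particular $u_j$ converges to a half-plane solution $U_\infty=af^1(x_2)_+^s$, and $a_j\to a$.

For $r\leq2T$, we apply \eqref{param} to consecutive balls in the chain $B_1,B_2,\dots,B_{4T}$, $B_{2T}(x)$, $B_T(x),\dots,B_r(x)$. This gives $|x\cdot\nu_{0,4T}|\leq C\delta$, $|\nu_{0,4T}-e_2|\leq C\eps T^\alpha$, and
$$
|\gamma_{x,r}-\gamma_{0,1}|+|\nu_{x,r}-e_2|\leq C\eps T^\alpha\log(4T/r).
$$
Consequently
\begin{equation}\label{chain}
|x_2|\leq C_1\delta,\qquad |u(y)-U(y-x)|\leq C\eps T^\alpha r^s\log\frac{4T}{r}\quad\text{if }|y-x|\leq r\leq2T.
\end{equation}
The two caps $B_{2T}\cap\{\pm x_2>C_1\delta\}$ do not meet $F(u)$. The upper one lies in $\Omega(u)$, because $u(Te_2)\neq0$ by \eqref{crude}. By Corollary \ref{clean} at scale $T$, the function $u$ vanishes on the lower one. Hence, for $y\in B_T$, there is $x\in F(u)\cap B_{2T}$ with $x_1=y_1$. Taking $r=|y_2|+C_1\delta$ in \eqref{chain}, and using $r\log(4T/r)\leq CT$, we obtain
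\begin{equation}\label{fine}
|u-U|\leq C\delta\,(|y_2|+\delta)^{s-1}\qquad\text{in }B_T.
\end{equation}
We claim that
\begin{equation}\label{deriv}
|D^iv_j(y)|\leq C\jp{y}^p(|y_2|+\eps)^{s-1-i}\qquad\text{for }|y|\leq10\ell,\ i\leq k.
\end{equation}
Take $T=4\jp{y}$, so that $\eps\leq\delta\leq C\eps\jp{y}^2$. If $y_2<-2C_1\delta$, then $v_j$ vanishes near $y$. If $|y_2|\leq2C_1\delta$, then $|D^iu|+|D^iU|\leq C\delta^{s-i}$ by \eqref{growth}. If $d=y_2>2C_1\delta$, consider
$$
f=\delta^{-1}d^{1-s}(u-U)(y+\tfrac d4\,\cdot\,).
$$
By \eqref{crude} and \eqref{fine} we have $|f|\leq C\jp{\cdot}^{s+\alpha}$, so $\|f\|_*\leq C$. By \eqref{eq}, $|Lf|\leq C\eps^sd^{s+1}/\delta\leq CT^s$ in $B_2$. Then \eqref{schauder} gives \eqref{deriv} in this case too.

It follows that $v_j$ converges to a function $v$ locally uniformly, weakly in $H^{k-1}_\loc$, and in $\|\cdot\|_*$. The limit satisfies $|v|\leq C(x_2)_+^{s-1}\jp{x}^{1+\alpha}$. Also $Lv=0$ in $\R^2_+$, because $|Lv_j|\leq\eps_j^{s-1}$ on compact subsets. Since $(t+\eps)^{2\theta-2}\leq\eps^{\theta-1}t^{\theta-1}$, estimates \eqref{deriv} and \eqref{cacc} give, for $|y|\leq5\ell$,
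\begin{equation}\label{norms}
\|v_j\|_{H^{k-1}(B_1(y))}+\eps^{\frac{1-\theta}2}\|v_j\|_{H^k(B_1(y))}+\eps\|v_j\|_{H^s(B_1(y))}\leq C\jp{y}^p.
\end{equation}

\smallskip
\emph{Step 2 -- The limit of the free boundaries.} Let $x^j\in F(u_j)$ be a bounded sequence with $x^j_1\to t$. By \eqref{chain}, $x_2^j/\eps_j$ is bounded. If $h$ is one of its limit points, then \eqref{chain} with $y=(t,\tau)$ and $r=2\tau$ yields
$$
|v(t,\tau)+sa\,h\,\tau^{s-1}f^1|\leq C\tau^s\log(2/\tau)\qquad\text{for }0<\tau\leq1,
$$
with $C$ locally bounded in $t$. Thus $h=h(t)$ is determined by $v$, and $q=x_2^{1-s}v$ extends continuously to $\overline{\R^2_+}$, with
\begin{equation}\label{trace}
q(t,0)=-sa\,h(t)f^1,\qquad h(0)=0,\qquad |h(t)|\leq C\jp{t}^{1+\alpha}.
\end{equation}
Moreover, $x_2/\eps_j-h(x_1)\to0$ uniformly on bounded parts of $F(u_j)$.

\smallskip
\emph{Step 3 -- Holomorphic variations.} We identify vector fields with complex functions. Let
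$$
X(z)=\omega\,(z-b+i)^{-N}=\omega'\int_0^\infty\mu^{N-1}e^{-\mu}e^{i\mu(z-b)}\,d\mu\qquad(x_2>-1),
$$
where $b\in\R$, $\omega\in\mathbb C$, and the integer $N$ is large in terms of $s$. Let $\phi=\phi(x_2)$ be a cut-off function equal to $1$ for $x_2\geq-1/2$ and to $0$ for $x_2\leq-3/4$. With $\zeta$ as in Section \ref{s4}, set
$$
X_\infty=\phi X,\qquad X_j=\zeta(\cdot/\ell_j)X_\infty,\qquad \cD_j=X_j\cdot\nabla+\tfrac{1-s}2\dv X_j\quad(j\leq\infty),
$$
and $Q_j=Q_{\cD_j}$. Since $\int_\R X\,dx_1=0$, we have $\int_{\R^2_+}\dv X_j=O(\ell^{1-N})=o(\eps)$. By Lemma \ref{firstvar} for $U_\infty$, also $Q_j(U_j)=(a_j/a)^2\int_{\R^2_+}\dv X_j=o(\eps)$. The error in Lemma \ref{firstvar} for $u_j$ is $O(\eps^s)$. Therefore
\begin{equation}\label{lin1}
2Q_j(U_j,v_j)+\eps_jQ_j(v_j)=\frac1{\eps_j}\int\big(\one_{\Omega(u_j)}-\one_{\R^2_+}\big)\dv X_j\,dx+o(1)\longrightarrow-2\int_\R h\re X'\,dx_1.
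\end{equation}
The limit follows from Step 2 and dominated convergence, because in $B_{2\ell}$ the two sets differ only where $|x_2|\leq C\eps\jp{x_1}^{1+\alpha}$.

To pass to the limit on the left, consider $A_j=L_0\cD_j+\cD_j^*L_0$. Its symbol of order $2s$ is
$$
2s|\xi|^{2s-2}\,\xi\cdot(DX_j)\xi-s|\xi|^{2s}\dv X_j,
$$
which vanishes on any open set where $X_j$ is holomorphic. By the composition formula, the term of order $2s-1$ is purely imaginary. On such an open set it is the principal symbol of a symmetric operator, so it vanishes too. Thus $A_j$ has order $2s-2$ where $X_j=X$.

Take the kernel of $L_0$ supported in $B_{1/100}$. Let $\eta_l$ be a partition of unity, made of lattice translates of one function, with $\supp\eta_l\subset B_{1/100}(y_l)$. Put $B^l=B_{1/10}(y_l)$. The term $\jp{\eta_lA_jf,g}$ depends only on the values of $f$, $g$ and $X_j$ in $B^l$. It is bounded by $C\jp{y_l}^{-N}\|f\|_{H^s(B^l)}\|g\|_{H^s(B^l)}$. If $X_j=X$ on $B^l$, then, as $k>s-1$,
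\begin{equation}\label{gain}
|\jp{\eta_lA_jf,g}|\leq C\jp{y_l}^{-N}\min\big\{\|f\|_{H^s(B^l)}\|g\|_{H^{k-1}(B^l)},\ \|f\|_{H^k(B^l)}\|g\|_{H^k(B^l)}\big\}.
\end{equation}
We sum over the balls that meet $B_{2\ell}$, using \eqref{norms}. There are three kinds.
\begin{itemize}
\item On the balls that meet $\{x_2<-1/2\}$ we have $v_j=0$.
\item The balls not contained in $B_\ell$ contribute $O(\ell^{p-N}/\eps)=o(1)$ to the left hand side of \eqref{lin1}.
\item On the remaining balls \eqref{gain} holds. They contribute $O(\eps^\theta)$ to $\eps Q_j(v_j)$. Their contribution to $Q_j(U_j,v_j)$ converges, by weak convergence in $H^{k-1}_\loc$ and dominated convergence in $l$.
\end{itemize}
In the terms of \eqref{Q} containing $L_1$ we move the derivative off $v_j$, and we use \eqref{L1}, \eqref{crude} and dominated convergence. We conclude that the left hand side of \eqref{lin1} tends to $2Q_\infty(U_\infty,v)$, defined by the same convergent sum and integrals.

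The same bounds show that $Q_\infty(U_\infty,v)$ is the limit of $Q_\infty(U_\infty,v(\cdot-te_2))$ as $t\to0^+$. Since $U_\infty$ is smooth and $LU_\infty=0$ in $\R^2_+$, the latter quantity equals $\int_{\R^2_+}L\cD_\infty U_\infty\cdot v(\cdot-te_2)$. Now
$$
\cD_\infty U_\infty=af^1\big(s\,(x_2)_+^{s-1}\im X+(1-s)(x_2)_+^s\re X'\big).
$$
By \eqref{explicit}, in $\R^2_+$ we have $L\cD_\infty U_\infty=a(1-s)\Gamma(s+1)f^1\re Y$. Here $Y=(2|D_1|)^sX'$ is a constant multiple of $(z-b+i)^{-N-1-s}$. We let $t\to0$ and recall that $\omega\in\mathbb C$ is arbitrary. Then \eqref{lin1} becomes
\begin{equation}\label{lin2}
a(s-1)\Gamma(s+1)\int_{\R^2_+}v^1\,Y\,dx=\int_\R h\,X'\,dx_1,\qquad v^1=v\cdot f^1.
\end{equation}

\smallskip
\emph{Step 4 -- Conclusion.} Since \eqref{lin2} holds for all $b$, it also holds for $\psi*v^1$ and $\psi*h$, with $\psi\in\mathcal S_0$. By Lemma \ref{linear}(i) and \eqref{trace}, $\psi*v^1=-sa\,x_2^{s-1}e^{-x_2|D_1|}(\psi*h)$. Using $\int_0^\infty t^{s-1}e^{-2\mu t}dt=\Gamma(s)(2\mu)^{-s}$, we obtain
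$$
\big(1+(s-1)a^2\Gamma(s+1)^2\big)\int_\R(\psi*h)\,X'\,dx_1=0\qquad\text{for all }b\in\R.
$$
The first factor is positive. For $\omega\neq0$, the Fourier transform of $X'|_\R$ is smooth and non-zero on $(0,\infty)$. Since $h$ is real, it follows that $\hat h$ is supported at the origin. By \eqref{trace}, $h(t)=\lambda t$ for some $\lambda\in\R$. Applying Lemma \ref{linear}(ii) to each component, we get
$$
v=-sa\lambda\,x_1(x_2)_+^{s-1}f^1+\gamma'(x_2)_+^s\qquad\text{for some }\gamma'\in\R^m.
$$
Let $P_j=(a_jf^1+\eps_j\gamma')(x_2-\eps_j\lambda x_1)_+^s$. Then $(P_j-U_j)/\eps_j\to v$ uniformly in $B_1$. Hence $\beta_{u_j}(0,1)\leq\|u_j-P_j\|_{L^\infty(B_1)}=o(\eps_j)$, a contradiction.
\end{proof}

\subsection{Proof of the main theorem}

\begin{prop}\label{epsreg}
Let $u_j\to u$ with $\Theta(u,0)=1/2$. There are $r_0,C>0$ such that the following holds for all large $j$. In $B_{r_0}$, the set $\Omega(u_j)$ is, up to a rotation, the supergraph of a function with $C^{1,\alpha}$ norm at most $C$. At every $x\in F(u_j)\cap B_{r_0}$ the expansion \eqref{expansion} holds for $u_j$, with error at most $C|y-x|^{s+\alpha}$, with $|\gamma|=a$ and $\|\gamma\|_{C^{0,\alpha}}\leq C$.
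\end{prop}
\begin{proof}
By Proposition \ref{flat} there is $r_1\in(0,1)$ such that, for large $j$, we have $\beta_{u_j}(x,r)\leq\eps_1$ whenever $x\in F(u_j)\cap B_{2r_1}$ and $r\leq r_1$. Fix such a $j$, with $R_j\geq4$, and a point $x_0\in F(u_j)\cap B_{r_1}$. Let
$$
\bar\beta(t)=\sup\{\beta_{u_j}(x,r):x\in F(u_j),\ |x-x_0|\leq t,\ r\leq t\}.
$$
Set $K=(1+C_0)r_1^{-\alpha}$ and define $t_0$ by $Kt_0^\alpha=\eps_1$. Then $\bar\beta(t)\leq Kt^\alpha$ for all $t\geq t_0$.

Suppose that this bound holds for all $t\geq t_1$, where $t_1\leq t_0$, and put $\eps=Kt_1^\alpha$. Let $x\in F(u_j)$ with $|x-x_0|\leq t_1$, and let $r\leq t_1$. Since $r\leq\eps$, the function $\tilde u=(u_j)_{x,r}$ belongs to $\cM_{1/\eps}$. Moreover
$$
\beta_{\tilde u}(y,t)=\beta_{u_j}(x+ry,rt)\leq\bar\beta\big(t_1(1+|y|+t)\big)\leq\eps(1+|y|+t)^\alpha.
$$
Lemma \ref{improve} gives $\bar\beta(t_1)\leq\eps/2$, so the bound holds for all $t\geq t_1/2$. By induction, $\beta_{u_j}(x_0,r)\leq Kr^\alpha$ for all $r>0$.

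Summing over dyadic scales, the best approximations at $x_0$ converge, and \eqref{expansion} follows. Their limit is a blow-up limit, so $|\gamma(x_0)|=a$. For two nearby points $x,x'$, we compare the expansions in $B_{|x-x'|}(x)$ by means of \eqref{param}. This gives
$$
|\gamma(x)-\gamma(x')|+|\nu(x)-\nu(x')|\leq C|x-x'|^\alpha,\qquad |(x-x')\cdot\nu(x')|\leq C|x-x'|^{1+\alpha}.
$$
So, in a ball of fixed small radius, $F(u_j)$ is contained in a Lipschitz graph in the direction $\nu(0)$, with small slope. As in Step 1 above, the upper cap lies in $\Omega(u_j)$ and $u_j$ vanishes on the lower cap. Hence, in a smaller ball, $F(u_j)$ is the whole graph. The last estimates show that this graph is $C^{1,\alpha}$, with inner normal $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The claims on densities and blow-up limits follow from Proposition \ref{compact}, Theorem \ref{weiss} and Proposition \ref{cones}. Part 1 follows by applying Proposition \ref{epsreg} to a convergent blow-up sequence at a point of density $1/2$.

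Let $x_0\in F(u)\cap D$ be arbitrary. We claim that there is $c>0$ such that every $x\in F(u)$ with $0<|x-x_0|<c$ is regular and satisfies
$$
\mathcal H^1\big(F(u)\cap B_{c|x-x_0|}(x)\big)\leq|x-x_0|.
$$
Otherwise, let $x_j$ violate the claim with $c=1/j$, and set $r_j=|x_j-x_0|$. Along a subsequence, $u_{x_0,r_j}\to u_0$ with $u_0$ homogeneous, and $(x_j-x_0)/r_j\to y$ with $|y|=1$. Then $u_{x_j,r_j}\to u_0(y+\cdot)$. By Proposition \ref{compact} we have $y\in F(u_0)$, and by Proposition \ref{cones} we have $\Theta(u_0,y)=1/2$. Proposition \ref{epsreg}, applied to $u_{x_j,r_j}$, gives a contradiction.

The claim proves part 2. It also shows that the length of $F(u)$ in $B_{2r}(x_0)\setminus B_r(x_0)$ is at most $Cr$ for small $r$. Summing over dyadic annuli, the length is finite near $x_0$.
\end{proof}

Corollary \ref{cor.spec} is now a consequence of Proposition \ref{spec} and Theorems \ref{thm1} and \ref{thm2}.

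\section{Existence of singular points}\label{s7}

In this last Section $m=1$. The coefficient $\gamma=\pm a$ in \eqref{expansion} is then constant along each regular arc. We construct a $\kappa$-minimizer whose free boundary enters a disc with one sign and leaves it with the other.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $g\in H^s(\R^2)$ have compact support, and let $\omega$ be a measurable weight with $0<\inf\omega\leq\sup\omega<\infty$. By the direct method, the functional
\begin{equation}\label{pen}
J(u)+\int_{\R^2}\omega\,|u-g|\,dx
\end{equation}
attains its minimum on $H^s\cap L^1$. A minimum point is a $\kappa$-minimizer in every open set where $\omega\leq\kappa$. If $g\neq0$ and $\omega$ is a large constant, it is non-zero and its support has finite measure, so its free boundary is not empty. By Proposition \ref{cones}, half-plane solutions therefore exist. That is, $\pm U$ are minimizers, where $U=a(x_2)_+^s$.

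\smallskip
\emph{Step 1 -- The penalized problem.} Let $\sigma\in C^\infty(\R)$ be odd and non-decreasing, with $\sigma'(0)>0$ and $\sigma=1$ on $[1,\infty)$. Let $g$ be the product of $\sigma(x_1)U$ with a compactly supported cut-off function equal to one on $B_6$. Set $p_\pm=(\pm4,0)$, $p_0=(0,4)$ and $B^i=B_1(p_i)$ for $i\in\{+,-,0\}$. Then $g=\pm U$ near $\overline{B^\pm}$. Near $\overline{B^0}$ the function $g$ is smooth, and $|g|+|\nabla g|\geq c>0$.

For $K\geq\kappa_0$, let $u_K$ minimize \eqref{pen} with $\omega=\kappa_0$ on the three discs and $\omega=K$ elsewhere. We claim that, if $\kappa_0$ is fixed large enough, then $u_K\rightharpoonup g$ in $H^s$ as $K\to\infty$.

By comparison with $g$, the family $u_K$ is bounded in $H^s\cap L^1$. Any weak limit $g+\varphi$ satisfies $\varphi=\varphi_++\varphi_-+\varphi_0$, with $\varphi_i\in H^s$ supported in $\overline{B^i}$, and
\begin{equation}\label{limitpen}
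J(g+\varphi)+\kappa_0\|\varphi\|_{L^1}\leq J(g).
\end{equation}
In particular $\|\varphi\|_{L^1}\leq1$ if $\kappa_0\geq J(g)$. The discs are at positive distance from each other, so
$$
J(g+\varphi)-J(g)\geq\sum_i\big(J(g+\varphi_i)-J(g)\big)-C\|\varphi\|_{L^1}^2.
$$
Since $\pm U$ is a minimizer and $L(g\mp U)$ is bounded near $\overline{B^\pm}$, we have $J(g+\varphi_\pm)-J(g)\geq-C\|\varphi_\pm\|_{L^1}$. Next, $|\varphi_0|+|\nabla\varphi_0|\geq c$ a.e.\ on $B^0\cap\{g+\varphi_0=0\}$. As $s>1$, interpolation gives
$$
|B^0\cap\{g+\varphi_0=0\}|\leq C\|\varphi_0\|_{H^1}^2\leq[\varphi_0]_s^2+C\|\varphi_0\|_{L^1}^2.
$$
Since $Lg$ is bounded near $\overline{B^0}$, we get $J(g+\varphi_0)-J(g)\geq-C\|\varphi_0\|_{L^1}$. Altogether $J(g+\varphi)-J(g)\geq-C\|\varphi\|_{L^1}$, with $C$ independent of $\kappa_0$. For $\kappa_0>C$, inequality \eqref{limitpen} forces $\varphi=0$. This proves the claim. The convergence also holds locally uniformly, in $H^k_\loc$ and in $\|\cdot\|_*$.

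\smallskip
\emph{Step 2 -- The free boundary on the circle $S=\partial B_4$.} Every point of $S\cap\{x_2>0\}$ has a neighborhood contained in $\Omega(u_K)$ for large $K$. Away from $p_0$ this follows from uniform convergence. Near $p_0$ the convergence is in $C^1$, by Proposition \ref{optimal} with $\kappa=\kappa_0$, and $\nabla g(p_0)\neq0$.

Let now $x\in S\cap\{x_2<0\}$, and choose $r<|x_2|$ with $\cN(g_{x,r})<\eps_0$. In $B_r(x)$ we have $g=0$, so replacing $u_K$ by $(1-\eta)u_K$ there does not increase the penalization. Thus Lemma \ref{nondeg} applies to $(u_K)_{x,r}$ with $\kappa=0$, and $u_K\equiv0$ in $B_{r/2}(x)$ for large $K$.

For each $j$ we can therefore choose $K_j$ so large that $u^j=u_{K_j}$ has the following properties. First, $|u^j-g|\leq j^{-s-1}$ in $B_6$. Second, of the two arcs of $S\setminus(B_{j^{-2}}(p_+)\cup B_{j^{-2}}(p_-))$, the upper one lies in $\Omega(u^j)$ and the lower one is disjoint from $\supp u^j$. In particular there are points $x_j^\pm\in F(u^j)\cap S\cap B_{j^{-2}}(p_\pm)$.

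The functions $u^j$ are uniformly bounded $\kappa_0$-minimizers in $B^\pm$. After a fixed cut-off, their rescalings $(u^j)_{x_j^\pm,1/j}$ belong to $\cM_{cj}$, with $M$ independent of $j$, and they converge to $\pm U$. So Proposition \ref{epsreg} applies. Passing to the limit in the uniform expansion \eqref{expansion}, we find $\nu(x_j^\pm)\to e_2$, and $\gamma(x_j^\pm)=\pm a$ for large $j$. In $B_{j^{-2}}(p_\pm)$ the free boundary is thus an almost horizontal graph, while $S$ is almost vertical. Hence, for large $j$, the set $F(u^j)$ meets $S$ exactly at $x_j^+$ and $x_j^-$, and it does so transversally.

\smallskip
\emph{Step 3 -- Conclusion.} Fix such a $j$. Theorem \ref{thm2} applies to $u^j$, which is a $K_j$-minimizer in $\R^2$. Suppose that it has no singular point in $B_4$. Then $F(u^j)\cap\overline{B_4}$ is a compact one-dimensional $C^1$ manifold with boundary $\{x_j^+,x_j^-\}$, so it contains an arc joining these two points. Along this arc $\gamma$ is continuous with values in $\{a,-a\}$, which contradicts $\gamma(x_j^\pm)=\pm a$. So a singular point exists. Any blow-up limit there is a homogeneous minimizer $u$ in $\R^2$ with $\Theta(u,0)>1/2$.

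For $n>2$, extend $u$ as a constant in the variables $x''\in\R^{n-2}$. By Plancherel's theorem, $[\varphi]_s^2\geq\int[\varphi(\cdot,x'')]_s^2\,dx''$. The other terms in \eqref{min} are the integrals in $x''$ of their planar versions. Thus the extension is a minimizer in $\R^n$, and its free boundary is singular along $\{0\}\times\R^{n-2}$.
\end{proof}

\end{document}
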